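\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\RP{\mathbb{RP}}
\newcommand\eps{\varepsilon}
\newcommand\cG{\mathcal{G}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\tr{\operatorname{tr}}

\begin{document}

\title{Sets with a subquadratic number of ordinary lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $n$ points in the real projective plane span at most $Kn$ ordinary lines, where $K\geq1$. We show that adding and deleting $O(K)$ points turns them into a collinear set, a B\"or\"oczky configuration, or a coset on an irreducible cubic. No relation between $n$ and $K$ is needed. Green and Tao proved this for $n\geq\exp\exp(CK^C)$, and raised the possibility of a structure theorem for sets with $o(n^2)$ ordinary lines. Our result confirms it, and determines the number of ordinary lines of every planar set up to a constant factor. It also gives a stability theorem for the orchard problem.
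\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A line is \emph{ordinary} for a finite planar set $P$ if it contains exactly two points of $P$. The Sylvester--Gallai theorem says that such a line exists unless $P$ is collinear. For a non-collinear set of $n$ points, Kelly and Moser \cite{km} found $3n/7$ ordinary lines, Csima and Sawyer \cite{cs} found $6n/13$ when $n>7$, and Green and Tao \cite{gt} found $n/2$ when $n$ is large. The last bound comes from a description of all sets with few ordinary lines, and that description is the subject of this paper.

For $m\geq 3$, let $X_{2m}\subset\RP^2$ consist of the points
\[ [\cos\tfrac{2\pi j}{m},\sin\tfrac{2\pi j}{m},1]\quad\text{and}\quad[-\sin\tfrac{\pi j}{m},\cos\tfrac{\pi j}{m},0],\qquad 0\leq j<m. \]
By a \emph{model} we mean a finite set of one of the following kinds:
\begin{enumerate}
\item[(i)] a collinear set;
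\item[(ii)] a projective image of some $X_{2m}$;
\item[(iii)] a coset $x+H$, with $3x\in H$, of a finite subgroup $H$ of the smooth real points of an irreducible cubic.
\end{enumerate}
Let $d(P)$ be the least value of $|P\triangle X|$ over all models $X$. Thus $d(P)\leq |P|$.

\begin{theorem}[Green--Tao {\cite[Theorem 1.5]{gt}}]\label{gt-thm}
There is an absolute constant $C$ for which the following holds. If a set $P$ of $n$ points spans at most $Kn$ ordinary lines, where $K\geq1$ and $n\geq\exp\exp(CK^C)$, then $d(P)=O(K)$.
\end{theorem}

This applies to sets with at most $n(\log\log n)^c$ ordinary lines, whereas a typical set has about $n^2/2$. In a remark after their Corollary 1.6, Green and Tao suggest that $o(n^2)$ ordinary lines might already force $d(P)=o(n)$; see also \cite[\S4.2]{green}. They prove two weaker statements in wider ranges. The first covers $P$ by $500K$ cubics \cite[Proposition 5.1]{gt}. The second \cite[Proposition 5.3]{gt} has errors polynomial in $K$, but it leaves unions of many lines unresolved and is vacuous for $K\geq n^{1/6}$.

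These results have since been applied to ordinary circles \cite{circles}, ordinary planes \cite{ls}, simplicial arrangements \cite{pt} and visibility graphs \cite{sarkar}. We know of no enlargement of the range in Theorem \ref{gt-thm}, and the recent paper \cite{sarkar} still quotes the double exponential. Quadratic lower bounds for ordinary lines are known for sets in three dimensions that are not concentrated on a plane, by work of de Zeeuw \cite{dz} and of Kroeker and Lund \cite{kl}. In the plane, Elekes and Szab\'o \cite{es} and Raz, Sharir and de Zeeuw \cite{rsz} obtain cubic structure from many collinear triples, provided that the points are already known to lie on a curve of bounded degree.

We remove the restriction on $n$ altogether.

\begin{theorem}[Full structure theorem]\label{main}
Let $K\geq1$, and let $P\subset\RP^2$ be a set of $n$ points spanning at most $Kn$ ordinary lines. Then $d(P)=O(K)$, with an absolute implied constant.
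\end{theorem}

The estimate is of the right order for every $P$. Write $N_k=N_k(P)$ for the number of lines containing exactly $k$ points of $P$.

\begin{corollary}[The number of ordinary lines]\label{count}
Every non-collinear set $P$ of $n$ points satisfies
\[ n(1+d(P))\ll N_2(P)\ll n(1+d(P)). \]
\end{corollary}

In particular $N_2(P)=o(n^2)$ if and only if $d(P)=o(n)$. Since every model lies on a cubic curve, possibly reducible, we also obtain the following.

\begin{corollary}[Sets far from a cubic]\label{far}
Let $\delta>0$. If no cubic curve contains more than $(1-\delta)n$ of the $n$ points of $P$, then $P$ spans $\gg\delta n^2$ ordinary lines.
\end{corollary}

The orchard problem asks for the largest possible value of $N_3$, which is $n^2/6-O(n)$. We can describe all sets that come within a small constant proportion of this maximum.

\begin{corollary}[Stability in the orchard problem]\label{orchard}
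Let $K\geq1$. A set of $n$ points with $N_3\geq n^2/6-Kn$ differs in $O(K)$ points from a model of kind \textup{(iii)}.
\end{corollary}

\emph{Remark.} We have not computed the implied constants, and we claim no improvement to the threshold beyond which the bound $n/2$ is known. Nor do we treat sets in which only a small proportion of the pairs lie in collinear triples.

\medskip
\emph{Notation.} The expressions $X\ll Y$ and $X=O(Y)$ both mean $|X|\leq CY$, where $C$ is absolute unless a subscript shows a dependence. The line dual to a point $p$ is $p^*$, and $P^*=\{p^*:p\in P\}$. Numbered references to \cite{gt} follow the arXiv version.

\medskip
\emph{Proof methods.} The first step is taken from \cite{gt}. By Melchior's identity \cite{melchior}, the arrangement $P^*$ looks like a triangular lattice near all but $O(Kn)$ of its vertices. By Chasles's theorem, the points of $P$ involved in such a patch lie on a cubic. (As noted in \cite{gt}, a related argument occurs in \cite{cg}.) When $K$ is a small multiple of $n$ the patches have bounded size, so there could be of order $n^2$ different local cubics. Two new arguments rule this out.

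The first, in Section \ref{scales-sec}, is an induction on scales. We divide the dual plane into cells, each crossed by at most $S$ lines, as in the proof of the Szemer\'edi--Trotter theorem in \cite{cegsw}. By B\'ezout's theorem, the curves that account for $S^{3/5}$ lines of a cell use almost disjoint sets of lines. It follows that almost every vertex whose cubic persists at scale $S^{2/3}$ has a cubic that persists at scale $S$. The exceptional proportion is a negative power of $S$, so the losses can be summed over all scales up to $n$.

This count does not work when the local cubic consists of three concurrent lines. In that case, treated in Section \ref{conc-sec}, the patch is part of a true lattice in an affine plane. We show that the patch would grow for ever unless it met irregular vertices at a definite rate at some scale. A one-dimensional covering lemma then bounds the total size of all such patches in terms of the number of irregular vertices. Neither argument uses the sum-product estimates of \cite[\S6]{gt}, where the double exponential arises.

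In Section \ref{inter-sec} we deduce that all but a small proportion of $P$ lies on one cubic. Section \ref{full-sec} reduces the error to $O(K)$, following the last stage of the proof in \cite{gt}. General tools are collected in Appendix \ref{tools}.

\section{The key examples}\label{examples-sec}

We first recall how collinearity on a cubic is described by a group. The first two parts below are \cite[Theorem 2.5, Proposition 7.3]{gt}, and the third is Menelaus's theorem.

\begin{proposition}[Group laws]\label{groups}\leavevmode
\begin{enumerate}
\item[(a)] The smooth real points of an irreducible cubic $\gamma$ form an abelian group $\gamma^*$, in which $a+b+c=0$ exactly when a line cuts out $a,b,c$ with multiplicity. If $\gamma$ is elliptic or acnodal, the group is $\R/\Z$ or $\R/\Z\times\Z/2\Z$. Otherwise it is $\R$ or $\R\times\Z/2\Z$.
\item[(b)] Let $\sigma$ be an irreducible conic and $\ell$ a line. There are an abelian group $G$ and bijections $\psi_\sigma:G\to\sigma\setminus\ell$ and $\psi_\ell:G\to\ell\setminus\sigma$ such that, for $a\neq b$, the points $\psi_\sigma(a),\psi_\sigma(b),\psi_\ell(c)$ are collinear exactly when $a+b+c=0$. If $\sigma$ meets $\ell$, then $G$ is $\R$ or $\R\times\Z/2\Z$. Otherwise $G=\R/\Z$, and in suitable coordinates
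\[ \psi_\sigma(a)=[\cos2\pi a,\sin2\pi a,1],\qquad \psi_\ell(c)=[\sin\pi c,\cos\pi c,0]. \]
\item[(c)] Three non-concurrent lines, with their intersection points removed, can each be parametrised by $\R^\times$ so that three points, one from each line, are collinear exactly when their parameters have product $1$.
\end{enumerate}
\end{proposition}

The ordinary lines of a model $X$ of kind (ii) or (iii) are tangents at points of $X$, so there are at most $|X|$ of them. The next lemma shows that almost any small change to $X$ creates many more.

\begin{lemma}[Lines through a point]\label{model-lines}
Let $X$ be a sufficiently large model of kind \textup{(ii)} or \textup{(iii)}.
\begin{enumerate}
\item[(a)] With at most one exception, every point $p\notin X$ lies on $\gg|X|$ lines that meet $X$ in exactly one point.
\item[(b)] Every point $p\in X$ lies on $\gg|X|$ lines that meet $X$ in exactly three points.
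\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $X=X_{2m}$. If $p\notin X$ is neither the origin nor a point at infinity, then \cite[Corollary 7.6]{gt}, which builds on \cite{pr}, gives $2m-O(1)$ lines through $p$ meeting $X$ exactly once. If $p\notin X$ is at infinity, the lines from $p$ to the $m$ vertices of the polygon will do, since every chord of the polygon has its direction in $X$. Each point of $X$ lies on at least $(m-2)/2$ chords, which gives (b).

Suppose that $X=x+H\subset\gamma^*$. As $H$ is large, $\gamma$ is elliptic or acnodal. If $p\notin\gamma^*$, then \cite[Lemma 7.7]{gt} gives $|X|/1000$ lines through $p$ meeting $X$ exactly once. If $p\in\gamma^*\setminus X$, then $-p-y\notin X$ for all $y\in X$, so every line from $p$ to $X$ meets $X$ once. If $p\in X$, then $p,y,-p-y$ are three distinct points of $X$ for all but $O(1)$ choices of $y\in X$.
\end{proof}

\section{Triangular structure and local cubics}\label{local-sec}

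From here to the end of Section \ref{inter-sec}, $P$ is a non-collinear set of $n$ points with $N_2\leq Kn$ and $K\geq1$. The integer $R\geq100$ is a parameter, to be fixed later.

Let $\Gamma$ be the graph that the lines $P^*$ draw in the dual plane. Its vertices $v$ correspond to the lines spanned by $P$. We call $p\in P$ a \emph{point of $v$} if $v\in p^*$, so that a vertex with $k$ points has degree $2k$. If $\Gamma$ has $F_s$ faces with $s$ sides, then Melchior's identity \cite[(3.5)]{gt} reads
\begin{equation}\label{melchior}
N_2=3+\sum_{k\geq4}(k-3)N_k+\sum_{s\geq4}(s-3)F_s.
\end{equation}

Call a vertex a \emph{defect} if its degree is not $6$, or it is a corner of a non-triangular face, or it lies on a line of $P^*$ with at most $10R$ vertices. Call it \emph{deep} if its graph distance from every defect exceeds $4R$.

\begin{lemma}[Few vertices near defects]\label{defects}
The vertices within distance $D$ of a defect have total degree $O_{R,D}(Kn)$.
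\end{lemma}

\begin{proof}
By \eqref{melchior}, the vertices of degree other than $6$ have total degree at most $12N_2$, and the non-triangular faces have at most $4N_2$ corners. The lines with at most $10R$ vertices contribute at most $10Rn$ further defects. This settles the case $D=0$. All remaining vertices have degree $6$, so raising $D$ by one multiplies the total by at most $7$.
\end{proof}

\emph{The grid at a deep vertex.} Regard $\{(i,j,k)\in\Z^3:i+j+k=0\}$ as the triangular lattice, and let $v$ be deep. Starting from $v$ and laying down one face after another, we obtain a map $\phi$ from the hexagon $|i|,|j|,|k|\leq4R$ to $\Gamma$. It has $\phi(0)=v$, and is an isomorphism on the six triangles around each interior point. No inconsistency arises, because the hexagon is simply connected and every vertex involved is surrounded by exactly six triangles.

Opposite edges at a vertex of $\Gamma$ are collinear. Hence there are points $p_i,q_j,r_k\in P$ such that the points of $\phi(i,j,k)$ are exactly $p_i,q_j,r_k$. Each row of the hexagon is mapped to a run of consecutive vertices on a line of $P^*$. These vertices are distinct, since the line has more than $10R$ vertices.

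The \emph{grid} at $v$ consists of the three \emph{families} $(p_i)$, $(q_j)$, $(r_k)$, with indices now restricted to $[-2R,2R]$. Its points are distinct. Indeed, $p_i$ and $q_j$ are different points of $\phi(i,j,-i-j)$, while for $i\neq i'$ the lines $p_i^*$ and $p_{i'}^*$ cross $q_0^*$ at different vertices. The other cases are symmetric. The grids at adjacent deep vertices are shifts of one another, up to relabelling.

The next lemma is a variant of \cite[Lemmas 4.4 and 4.5]{gt}.

\begin{lemma}[The local cubic]\label{local}
The grid at a deep vertex $v$ lies on a unique cubic $\gamma(v)$, which has one of four types:
\begin{itemize}
\item \emph{irreducible};
\item \emph{conic}: an irreducible conic containing two families, and a line containing the third;
\item \emph{triangle}: three non-concurrent lines, each containing one family;
\item \emph{concurrent}: three distinct concurrent lines, each containing one family.
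\end{itemize}
No point of the grid lies on two components. Adjacent deep vertices have the same cubic.
\end{lemma}

\begin{proof}
Given a lattice point $(i,j,k)$, consider the nine points $p_{i+s},q_{j+s},r_{k+s}$ with $|s|\leq1$. The six neighbours of $(i,j,k)$ correspond to two triples of lines that meet in exactly these nine points. By Chasles's theorem \cite[Proposition 4.1]{gt}, a cubic through eight of them contains the ninth.

Choose a cubic $\gamma$ through $p_2$ and eight of the nine points belonging to $(0,0,0)$. It contains the ninth. The lattice points
\[ (1,-1,0),\quad(1,0,-1),\quad(0,-1,1),\quad(0,1,-1),\quad(-1,1,0) \]
then place $q_{-2},r_{-2},r_2,q_2,p_{-2}$ on $\gamma$ in turn. Suppose that all points with indices in $[-m,m]$ lie on $\gamma$, where $2\leq m<2R$. The lattice point $(m,-1,1-m)$ adds $p_{m+1}$, and the other five new points are added symmetrically. So $\gamma$ contains the grid.

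Suppose that $\gamma$ contains a line $\ell$. Among the seven disjoint collinear triples $\{p_i,q_i,r_{-2i}\}$ with $|i|\leq3$, at least four span a line not contained in $\gamma$. Each such line meets $\gamma$ only in the triple, so the triple has a point on $\ell$. Thus every line in $\gamma$ contains at least four points of $P$.

It follows that no triple $\{p_i,q_j,r_k\}$ with $i+j+k=0$ spans a line in $\gamma$. The line it spans therefore meets $\gamma$ in three simple points. So $\gamma$ has no repeated component, each grid point lies on only one component, and each such triple has exactly one point on $\ell$.

Let $a_i,b_j,c_k\in\{0,1\}$ record whether $p_i,q_j,r_k$ lie on $\ell$. Then $a_i+b_j+c_k=1$ whenever $i+j+k=0$, so $a_{i+1}-a_i=b_1-b_0$ for all $i$. This forces $(a_i)$ to be constant, and likewise $(b_j)$ and $(c_k)$. Hence $\ell$ contains exactly one family, which gives the four types.

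Finally, by B\'ezout's theorem, a cubic through ten points of each family contains every component of $\gamma$. This proves uniqueness and the last assertion.
\end{proof}

We give $v$ the type of $\gamma(v)$. A reducible local cubic can be partly recovered from a single point on a single component.

\begin{lemma}[Rigidity]\label{rigid}
Let $C$ be the conic at a vertex $v$ of conic type, or one of the three lines at a vertex $v$ of triangle or concurrent type. Let $(x_i)$ be a family of the grid lying on $C$.
\begin{enumerate}
\item[(a)] The points $x_i$ are consecutive in the cyclic order of $P\cap C$.
\item[(b)] The set of complex points at which $C$ meets the other components of $\gamma(v)$ is determined by $P$, $C$ and $x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $p_i\in C=\ell_1$, $q_j\in\ell_2$ and $r_k\in\ell_3$. Projection from $q_0$ identifies $\ell_1$ with $q_0^*$. It sends points of $P$ to vertices, and sends $p_i,p_{i+1}$ to adjacent vertices. This proves (a).

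Let $\tau:\ell_1\to\ell_1$ be projection to $\ell_2$ from $r_0$, followed by projection back from $r_{-1}$. Then $\tau(p_i)=p_{i+1}$. A point is fixed by $\tau$ exactly when it lies on $\ell_2$ or on the line $r_0r_{-1}=\ell_3$.

Now suppose that $q_j,r_k\in C=\sigma$ and $p_i\in\ell$. Projecting from $r_0$, we see that one of the two arcs between $q_j$ and $q_{j+1}$ contains no point of $P$, except possibly $r_0$. The same holds with $r_1$ in place of $r_0$. The two arcs so found coincide, since $P\cap\sigma$ has further points. This proves (a).

For $p\notin\sigma$, let $\iota_p$ be the involution of $\sigma$ cut out by the lines through $p$. Then $\tau=\iota_{p_{-1}}\iota_{p_0}$ sends $q_j$ to $q_{j+1}$. A complex point $q$ is fixed by $\tau$ exactly when the lines $qp_0$ and $qp_{-1}$ coincide, that is, when $q\in\ell$.

In both cases, (a) shows that $P$, $C$ and $x_0$ determine $x_{-2},\dots,x_2$ up to reversal. A projective transformation of $C$ is determined by three values. So they also determine $\tau$ up to inversion, and hence its fixed points.
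\end{proof}

\section{From local cubics to global cubics}\label{scales-sec}

In this section we consider only deep vertices that are not of concurrent type. We attach to their cubics certain subsets of $P$, called \emph{blocks}.

If $\gamma$ has irreducible or conic type, it has one block, labelled by $\gamma$. This consists of those points of deep vertices with cubic $\gamma$ that lie on the non-linear component. If $\gamma$ is a triangle with corners $x,y,z$, it has three blocks $B(x,y)$, $B(y,z)$, $B(z,x)$, labelled by unordered pairs. Here $B(x,y)$ consists of the points on the line $xy$ that are points of some deep vertex whose cubic is a triangle with corners at $x$ and $y$. Different triangles may share a block.

Blocks with different labels have at most nine points in common. If they lie on different irreducible curves, this is B\'ezout's theorem. If they lie on the same curve, they are disjoint by Lemma \ref{rigid}(b). Here we use that a line is determined by its complex intersection with a given conic.

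\begin{definition}[Persistence]
Let $S\geq1$. A deep vertex $v$, not of concurrent type, is \emph{$S$-persistent} if the following holds for each point $p$ of $v$ that lies in a block of $\gamma(v)$. Among the vertices within $S$ steps of $v$ along $p^*$, at least $S^{9/10}$ are deep and have cubic $\gamma(v)$.
\end{definition}

Let $v$ be $S$-persistent and let $C$ be a component of $\gamma(v)$. Choose a point $p$ of $v$ lying in a block of $\gamma(v)$, and not on $C$ in the triangle case. Every deep vertex on $p^*$ with cubic $\gamma(v)$ has a point other than $p$ on $C$, and distinct vertices give distinct points. Therefore
\begin{equation}\label{supply}
\parbox{0.8\textwidth}{the vertices within $S$ steps of $v$ along $p^*$ have at least $S^{9/10}$ points on $C$, and if $\gamma(v)$ has a block on $C$ then these points can be taken in that block.}
\end{equation}

\begin{lemma}[Passing to the next scale]\label{step}
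If $S\leq n$ exceeds a suitable absolute constant, then the number of vertices that are $S^{2/3}$-persistent but not $S$-persistent is $O(S^{-1/20}n^2)$.
\end{lemma}

\begin{proof}
Work in an affine chart of the dual plane that contains every vertex. By Theorem \ref{cutting}, we can divide it into $O(n^2/S^2)$ convex cells with at most three sides, so that the interior of each meets at most $S$ lines of $P^*$.

A vertex in the relative interior of a side lies on a line that enters the cell. So each cell has $O(S)$ vertices on its boundary, and we discard these. For each cell and each line crossing it, we also discard the first and last $\lceil S^{2/3}\rceil$ vertices of the line inside the cell. In all, $O(S^{-1/3}n^2)$ vertices are discarded.

Fix an open cell $\Delta$. Let $Z$ be the set of $p\in P$ such that $p^*$ meets $\Delta$, and put $m(B)=|B\cap Z|$ for each block $B$. Call $B$ \emph{rich} if $m(B)\geq S^{3/5}$. By Lemma \ref{packing},
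\begin{equation}\label{rich-sum}
\sum_{B\text{ rich}}m(B)\leq2S.
\end{equation}
Let $f(\gamma)$ count the undiscarded vertices in $\Delta$ with cubic $\gamma$ that are $S^{2/3}$-persistent but not $S$-persistent. It suffices to prove that $\sum_\gamma f(\gamma)\ll S^{39/20}$.

If $f(\gamma)>0$, then all blocks of $\gamma$ are rich, by \eqref{supply} at scale $S^{2/3}$. A line of $P^*$ has at most $S$ vertices in $\Delta$, and they are consecutive. So each vertex counted by $f(\gamma)$ lies on a line $p^*$, with $p\in Z$ in a block of $\gamma$, that has fewer than $S^{9/10}$ vertices with cubic $\gamma$ in $\Delta$. Hence
\begin{equation}\label{f-bound}
f(\gamma)\leq S^{9/10}\sum_{B\text{ a block of }\gamma}m(B).
\end{equation}
Distinct cubics of irreducible or conic type have differently labelled blocks. By \eqref{rich-sum}, they contribute at most $2S^{19/10}$ in total.

Let $\gamma$ be a triangle whose blocks have $m$-values $m_1\geq m_2\geq m_3$. Then $f(\gamma)\leq3S^{9/10}m_1$ by \eqref{f-bound}. Also $f(\gamma)\leq m_2m_3$, as two points determine a vertex. Taking the geometric mean gives
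\[ f(\gamma)\ll S^{9/20}(m_1m_2m_3)^{1/2}. \]
Define a symmetric matrix $A$, indexed by the corners of all the triangles, by $A_{xy}=m(B(x,y))^{1/2}$ if $B(x,y)$ is a rich block and $A_{xy}=0$ otherwise. We use the trace form of the Loomis--Whitney inequality. Together with \eqref{rich-sum} it gives
\[ \sum_{\gamma\text{ a triangle}}f(\gamma)\ll S^{9/20}\tr(A^3)\leq S^{9/20}(\tr A^2)^{3/2}\ll S^{39/20}. \qedhere \]
\end{proof}

\begin{proposition}[Most local cubics persist]\label{persist}
Suppose that $R$ exceeds a suitable absolute constant and that $n>R$. Then all but $O(R^{-1/20}n^2)+O_R(Kn)$ of the deep vertices not of concurrent type are $n$-persistent.
\end{proposition}

\begin{proof}
Put $S_t=n^{(2/3)^t}$, and let $T$ be least with $S_T\leq R$. If such a vertex is at distance more than $5R$ from all defects, then every vertex within distance $R$ of it is deep and has the same cubic. It is therefore $S_T$-persistent. Lemma \ref{defects} bounds the number of exceptions by $O_R(Kn)$. Now apply Lemma \ref{step} at the scales $S_{T-1},\dots,S_0=n$. Since $S_{T-1-j}>R^{(3/2)^j}$, we have $\sum_{t<T}S_t^{-1/20}\ll R^{-1/20}$.
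\end{proof}

\section{Three concurrent lines}\label{conc-sec}

The aim of this section is the following bound.

\begin{proposition}[Few concurrent vertices]\label{conc}
There are $O_R(Kn)$ deep vertices of concurrent type.
\end{proposition}

\emph{The lattice at a vertex.} Let $v$ have concurrent type, with its families on lines $\ell_1,\ell_2,\ell_3$ through a point $o$. In the affine plane obtained by deleting $o^*$, the three families become three classes of parallel lines. Choose non-constant affine functions $\xi_1,\xi_2,\xi_3$ that are constant on the lines of the respective classes, vanish at $v$, and satisfy $\xi_1+\xi_2+\xi_3=0$.

The values of these functions on $p_i^*,q_j^*,r_k^*$ sum to zero whenever $i+j+k=0$. So they form three arithmetic progressions with the same difference, and after rescaling
\[ p_i^*=\{\xi_1=i\},\qquad q_j^*=\{\xi_2=j\},\qquad r_k^*=\{\xi_3=k\}. \]
We use these formulae to define $p_i,q_j,r_k$ for all integers, whether or not the points belong to $P$. The resulting infinite set of lines is the \emph{lattice} $\Lambda(v)$. Its triple points $(i,j,k)$ are \emph{nodes}, and the closed segment between two neighbouring nodes is a \emph{link}. A link on a line of $P^*$ is \emph{marked} if it contains a vertex of $\Gamma$ that is not deep.

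For a lattice $\Lambda$, let $\cG(\Lambda)$ be the set of vertices $v$ of concurrent type with $\Lambda(v)=\Lambda$. These sets are finite and disjoint, and $\cG(\Lambda)$ consists of nodes of $\Lambda$. If $v\in\cG(\Lambda)$, then its neighbours in $\Gamma$ are the six neighbouring nodes, and those that are deep also lie in $\cG(\Lambda)$. Call a line of $\Lambda$ \emph{active} if it passes through a vertex of $\cG(\Lambda)$.

\begin{lemma}[Recognising the lattice]\label{recog}
Let $w$ be the node where two active lines $p_i^*$ and $q_j^*$ of $\Lambda$ cross. Suppose that, on each of these lines, the three links on either side of $w$ are unmarked. Then $w$ is a deep vertex. Either $w\in\cG(\Lambda)$, or the third line of $P^*$ through $w$ is the \emph{diagonal} $\{\xi_1-\xi_2=i-j\}$.
\end{lemma}

\begin{proof}
As $q_j^*$ is active, the points $q_j,\dots,q_{j+3}$ belong to $P$. Their duals cross $p_i^*$ within three links of $w$. All vertices on these links are deep, so all have the cubic $\gamma(w)$. This cubic thus contains four points of $\ell_2$, and hence contains $\ell_2$. In the same way it contains $\ell_1$, so it consists of three lines.

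Apply Lemma \ref{rigid}(a) both at $w$ and at vertices of $\cG(\Lambda)$ on $p_i^*$ and $q_j^*$. It shows that two of the families at $w$ are $(p_{i+s})_s$ and $(q_{j+s})_s$, each possibly reversed. If both or neither are reversed, the third family consists of lines of $\Lambda$ and $w\in\cG(\Lambda)$. Otherwise the third line through $w$ also passes through $p_{i+1}^*\cap q_{j+1}^*$, so it is the diagonal.
\end{proof}

\emph{Exposed vertices.} One vertex that is not deep may mark links of many different lattices, so we cannot count marked links directly. We use instead a notion that does not refer to any lattice.

Fix an affine coordinate $t$ on each line $p^*\in P^*$, finite at all vertices. For a vertex $w\in p^*$, let $g(w)$ be the distance in this coordinate from $w$ to the nearest other vertex of $p^*$. Given $M\geq1$, say that $w$ is \emph{$M$-exposed on $p^*$} if, for some $N\geq8$, there are $N$ vertices of $p^*$ that are not deep, are at least $g(w)/M$ apart from one another, and all lie within $MNg(w)$ of $w$.

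Apply Lemma \ref{line-lemma} on each line and sum, using Lemma \ref{defects}. This shows that
\begin{equation}\label{exposed}
\#\{\text{vertices $M$-exposed on some line}\}=O_{M,R}(Kn).
\end{equation}

\begin{lemma}[Marked links expose a row]\label{row}
For each $0<\theta\leq1/100$ there are $M$ and $L_0\geq100$, depending only on $\theta$, with the following property. Let $L\geq L_0$, and consider a run of at most $4L$ consecutive links on a line $p^*\in P^*$ of a lattice $\Lambda$. If at least $L/10$ of its nodes lie in $\cG(\Lambda)$ and are not $M$-exposed on $p^*$, then at most $\theta L$ of its links are marked.
\end{lemma}

\begin{proof}
Parametrise the line by a real variable $s$, affine with respect to $\Lambda$, so that the nodes are the integers. The run is then an interval $I$ of length at most $4L$. The coordinate $t$ is a M\"obius function of $s$, so
\[ |t(s)-t(s')|=|s-s'|\,u(s)u(s'), \]
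where $u$ is either constant or of the form $\kappa/|s-s_0|$. Let $I'$ be $I$ in the first case, and $\{s\in I:|s-s_0|\geq\theta L/8\}$ in the second. On $I'$ the function $u$ varies by a factor of at most $33/\theta$. Hence, with $A=(33/\theta)^2$, there is $\rho>0$ such that
\begin{equation}\label{bilip}
\rho|s-s'|\leq|t(s)-t(s')|\leq A\rho|s-s'|\qquad(s,s'\in I').
\end{equation}

Take $L_0=\lceil32/\theta\rceil$ and $M=16A/\theta$. At most $\theta L/4+2$ links of the run fail to lie in $I'$. So there is a node $w\in\cG(\Lambda)$, not $M$-exposed on $p^*$, with both adjacent links in $I'$. Its neighbours on $p^*$ are the adjacent nodes, and so $\rho\leq g(w)\leq A\rho$.

Suppose that more than $\theta L$ links are marked. At least $\theta L/2$ of them lie in $I'$. Keeping those of one parity, we find $N\geq\theta L/4\geq8$ vertices in $I'$ that are not deep and whose parameters $s$ differ pairwise by at least $1$. By \eqref{bilip} they are at least $\rho\geq g(w)/M$ apart, and they lie within $4LA\rho\leq MNg(w)$ of $w$. Thus $w$ is $M$-exposed on $p^*$, a contradiction.
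\end{proof}

For a node $v$ and real $L\geq1$, let $\cH(v,L)$ be the hexagon of nodes whose three indices each differ from those of $v$ by at most $L$. Let $\cE(\Lambda)$ be the set of vertices in $\cG(\Lambda)$ that are $M$-exposed on some line.

\begin{lemma}[Growth of a patch]\label{growth}
There is an absolute constant $\theta>0$ for which the following holds, with $M$ and $L_0$ as in Lemma \ref{row}. If $\cH(v,L_0)\subset\cG(\Lambda)$, then
\[ |\cE(\Lambda)\cap\cH(v,L)|>\theta L^2\quad\text{for some }L\geq1. \]
\end{lemma}

\begin{proof}
Take $v$ as the origin, and write $\cG$, $\cE$, $\cH_L$ for $\cG(\Lambda)$, $\cE(\Lambda)$, $\cH(v,L)$. Suppose that $|\cE\cap\cH_L|\leq\theta L^2$ for all $L\geq1$. Consider the statement
\begin{equation}\label{dense}
|\cH_L\setminus\cG|\leq L^2/100.
\end{equation}
It is true for $L=L_0$. We shall show that if it holds for some $L\geq L_0$, then it holds for $L'=3L/2$. This is impossible, since $\cG$ is finite. The implied constants below do not depend on $\theta$.

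Call a line of $\Lambda$ \emph{sound} if at least $L/10$ of its nodes in $\cH_{L'}$ belong to $\cG\setminus\cE$. A sound line is active. Its part in $\cH_{L'}$, extended by three links at each end, has at most $4L$ links, and by Lemma \ref{row} at most $\theta L$ of these are marked.

Call a node of $\cH_{L'}$ \emph{obstructed} if it belongs to $\cE$, or if on some sound line through it one of the three links on either side is marked. There are $O(L)$ sound lines, so there are $O(\theta L^2)$ obstructed nodes. Lemma \ref{recog} applies at every unobstructed node where two sound lines cross.

\emph{Step 1: the old lines.} At most $L^2/50$ nodes of $\cH_L$ lie outside $\cG\setminus\cE$. A line of $\Lambda$ with index in $[-L,L]$ has at least $L$ nodes in $\cH_L$. So in each of the three classes, at most $L/40$ of these lines are not sound.

A diagonal $\{\xi_1-\xi_2=e\}$, where $e$ is an integer with $|e|\leq L/2$, contains at least $L-1$ nodes of $\cH_L$. If it belongs to $P^*$, then none of those nodes lies in $\cG$, because the only lines of $P^*$ through a vertex of $\cG$ are its three lattice lines. By \eqref{dense}, at most $L/40$ of these diagonals belong to $P^*$.

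\emph{Step 2: the new lines.} Let $|k|\leq L'$. The line $r_k^*$ has at least $L/2-1$ nodes $(i,j,k)$ with $|i-j|\leq L/2$, and all of them have $|i|,|j|\leq L$. Each of $i$, $j$ and $i-j$ takes distinct values at these nodes. By Step 1, at least $L/2-1-3L/40\geq L/4$ of them have $p_i^*$ and $q_j^*$ sound, and lie on no diagonal $\{\xi_1-\xi_2=e\}$ of $P^*$.

By Lemma \ref{recog}, each of those nodes is either obstructed or in $\cG\setminus\cE$. So $r_k^*$ is sound unless it contains at least $L/10$ obstructed nodes, which happens for $O(\theta L)$ values of $k$. By symmetry, all but $O(\theta L)$ lines of $\Lambda$ with index in $[-L',L']$ are sound.

\emph{Step 3: the new nodes.} All but $O(\theta L^2)$ nodes of $\cH_{L'}$ are therefore unobstructed and lie on three sound lines. By Lemma \ref{recog} such a node is deep, so it lies on no fourth line of $P^*$. The diagonal alternative is thus excluded, and the node belongs to $\cG$. If $\theta$ is small enough, this proves \eqref{dense} for $L'$.
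\end{proof}

\begin{proof}[Proof of Proposition \ref{conc}]
Fix $\theta,M,L_0$ as in Lemma \ref{growth}. If $v\in\cG(\Lambda)$ and all vertices within distance $L_0$ of $v$ are deep, then $\cH(v,L_0)\subset\cG(\Lambda)$. By Lemma \ref{defects}, this covers all but $O_R(Kn)$ vertices of concurrent type.

Fix $\Lambda$. For each $v$ with $\cH(v,L_0)\subset\cG(\Lambda)$, choose a hexagon $\cH(v,L_v)$ as in Lemma \ref{growth}. By the Vitali covering lemma there is a disjoint subfamily whose threefold enlargements contain all these $v$. Their number is therefore
\[ \ll\sum L_v^2\leq\theta^{-1}|\cE(\Lambda)|, \]
where the sum is over the subfamily. The sets $\cE(\Lambda)$ are disjoint, so summing over $\Lambda$ and using \eqref{exposed} completes the proof.
\end{proof}

\section{An intermediate structure theorem}\label{inter-sec}

We now combine the last two sections. After this we shall not need the dual arrangement again.

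\begin{proposition}[Intermediate structure theorem]\label{inter}
For every $\eps>0$ there is $c>0$ such that, if $1\leq K\leq cn$, then all but $\eps n$ points of $P$ lie on one of the following:
\begin{enumerate}
\item[(i)] a line;
\item[(ii)] the union of an irreducible conic and a line, each of which contains between $(\frac12-\eps)n$ and $(\frac12+\eps)n$ points of $P$;
\item[(iii)] an irreducible cubic.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eta>0$ be small in terms of $\eps$. Choose $R$ large in terms of $\eta$, and then $c$ small in terms of $\eta$ and $R$. Note that $n\geq1/c$ is large. By Lemma \ref{defects} and Propositions \ref{persist} and \ref{conc}, all but $O(\eta n^2)$ vertices of $\Gamma$ are $n$-persistent.

Call an irreducible curve of degree at most three \emph{large} if it contains at least $n^{9/10}$ points of $P$. By Lemma \ref{packing} there are $O(n^{2/5})$ large curves, so $O(n^{4/5})$ points of $P$ lie on more than one. Let $P'$ be the set of points of $P$ lying on exactly one large curve, and denote that curve by $h(p)$.

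By \eqref{supply}, the cubic of an $n$-persistent vertex has only large components, and its blocks have at least $n^{9/10}$ points. Call a vertex \emph{tame} if it is $n$-persistent and its three points lie in $P'$. All but $O(\eta n^2)$ vertices are tame. If $p$ is a point of a tame vertex $v$, then $h(p)$ is the component of $\gamma(v)$ through $p$.

\medskip
\emph{Step 1: most pairs are regular.} Call a pair $\{p,q\}\subset P$ \emph{regular} if $p^*\cap q^*$ is tame, or if $p,q\in P'$ and $h(p)=h(q)$ is a line. We count the irregular pairs according to the number $k$ of points of $P$ on the line $pq$.
\begin{itemize}
\item Those with $k=3$ number $O(\eta n^2)$.
\item Those with $k=2$ or $4\leq k\leq1/\eta$ number $O(Kn/\eta)$, by \eqref{melchior}.
\item Those with $1/\eta<k<n^{9/10}$ number $O(\eta n^2+n^{19/10})$, by Theorem \ref{st} and a dyadic summation.
\item Those with $k\geq n^{9/10}$ contain a point on two large curves, and so number $O(n^{9/5})$.
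\end{itemize}
Hence there are $O(\eta n^2)$ irregular pairs.

\medskip
\emph{Step 2: few tame vertices have triangle type.} Let $\gamma$ be a triangle that is the cubic of $\mu\geq1$ tame vertices. Let $A_1,A_2,A_3$ be the intersections of its blocks with $P'$. Each has at least $n^{9/10}/2$ points.

A point $p\in P'$ that lies in such a block determines the side $h(p)$ and, by Lemma \ref{rigid}(b), the two corners on that side. Two sides with their corners determine a triangle. So a pair with its points in two different sets $A_i$ arises from only one $\gamma$, and it is regular exactly when its vertex is tame with cubic $\gamma$. The number of irregular pairs of this form is therefore
\[ \nu=(|A_1||A_2|-\mu)+(|A_2||A_3|-\mu)+(|A_3||A_1|-\mu), \]
where each bracket is non-negative.

Suppose that $\nu\leq\beta\mu$ for a small absolute constant $\beta$. Then the sizes $|A_i|$ agree up to a factor $1+\beta$. Moreover, all but $\beta|A_1||A_2|$ pairs in $A_1\times A_2$ are collinear with a point of $A_3$. By Propositions \ref{groups}(c) and \ref{almost}, $\R^\times$ has a finite subgroup of order at least $|A_1|/2>2$, which is false.

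So $\mu\ll\nu$. Summing over $\gamma$ and using Step 1, we find that $O(\eta n^2)$ tame vertices have triangle type.

\medskip
\emph{Step 3: a typical point.} Call $p,q$ \emph{partners} if they form a regular pair and $p^*\cap q^*$ is not a tame vertex of triangle type. Call $p$ \emph{typical} if it has at least $(1-\sqrt\eta)n$ partners. By Steps 1 and 2, all but $O(\sqrt\eta\,n)$ points are typical. Every typical point lies in $P'$.

If $h(p)$ is an irreducible cubic for some typical $p$, then it contains all partners of $p$, and (iii) holds.

Suppose that $h(p)$ is a conic $\sigma$ for some typical $p$. By Lemma \ref{rigid}(b), all tame vertices on $p^*$ have the same cubic $\sigma\cup\ell$. Each supplies one partner of $p$ on $\sigma\setminus\ell$ and one on $\ell\setminus\sigma$, and these are all the partners of $p$. So (ii) holds.

In the remaining case $h(p)$ is a line for every typical $p$. Fix one such $p$. A partner $q$ of $p$ that is not on $h(p)$ comes from a tame vertex of conic type. Then $h(q)$ is a conic, so $q$ is not typical. Thus all but $O(\sqrt\eta\,n)$ points lie on $h(p)$, and (i) holds.
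\end{proof}

\section{The full structure theorem}\label{full-sec}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\eps$ be a small absolute constant, and let $c\leq\eps$ be as in Proposition \ref{inter}. If $P$ is collinear or $K>cn$, there is nothing to prove. So we may apply that proposition.

In case (i), each point of $P$ off the line lies on at least $(1-2\eps)n$ ordinary lines that join it to a point of $P$ on the line. So there are $O(K)$ such points, and we are done.

In cases (ii) and (iii) we first find a model close to $P$, as in \cite[Lemmas 7.2 and 7.4]{gt}. In case (ii), put $A=\psi_\sigma^{-1}(P)$ and $B=\psi_\ell^{-1}(P)$, in the notation of Proposition \ref{groups}. In case (iii), put $A=B=P\cap\gamma^*$.

If $a\neq a'$ are in $A$ and $-a-a'\notin B$, then the line through the two corresponding points is ordinary or passes through one of the $O(\eps n)$ points of $P$ not represented in $A$ or $B$. No line contains more than three of the points represented in $A$. Hence $-a-a'\in B$ for all but $O(\eps n^2)$ pairs $(a,a')\in A^2$.

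Apply Proposition \ref{almost} to $A,A,-B$. It gives a finite subgroup $H$ of order $\gg n$, with two cosets close to $A$, which must therefore coincide. So for some $x$,
\[ |A\triangle(x+H)|+|B\triangle(-2x+H)|=O(\eps n). \]
In case (iii) we have $A=B$, so $3x\in H$, and we put $X=x+H$. In case (ii) the group must be $\R/\Z$, since $H$ is large. We use the coordinates of Proposition \ref{groups}(b) and rotate so that $x=0$. Then $X=\psi_\sigma(H)\cup\psi_\ell(H)$ is the set $X_{2|H|}$. In both cases $X$ is a model and $|P\triangle X|=O(\eps n)$.

Now let $p\in P\triangle X$, other than the one possible exception in Lemma \ref{model-lines}(a). That lemma gives $\gg n$ lines through $p$, meeting $X$ in exactly one point if $p\notin X$ and in exactly three points if $p\in X$. Only $O(\eps n)$ of these lines contain a second point of $P\triangle X$. Each of the others is an ordinary line of $P$ on which $p$ is the only point of $P\triangle X$. For small $\eps$ we conclude that
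\[ Kn\geq N_2(P)\gg(|P\triangle X|-1)\,n, \]
and so $|P\triangle X|=O(K)$.
\end{proof}

\section{Ordinary lines and the orchard problem}

\begin{proof}[Proof of Corollaries \ref{count} and \ref{far}]
Theorem \ref{main} with $K=1+N_2/n$ gives $n(1+d(P))\ll n+N_2$. The bound $N_2\geq3n/7$ of \cite{km} then gives the lower estimate.

For the upper estimate, take a model $X$ with $|P\triangle X|=d(P)$. It spans at most $|X|\leq2n$ ordinary lines. An ordinary line of $P$ that is not ordinary for $X$ joins a point of $P\triangle X$ to another point of $P$. There are at most $n\,d(P)$ such lines.

Under the hypothesis of Corollary \ref{far}, the set $P$ is not collinear and $d(P)\geq\delta n$, so the lower estimate applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{orchard}]
We may assume that $K\leq cn$ for a small absolute constant $c$, as the claim is trivial otherwise. Counting pairs of points gives
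\[ N_2+\sum_{k\geq4}\binom k2N_k=\binom n2-3N_3\leq3Kn. \]
By Theorem \ref{main}, $P$ is within $O(K)$ points of a model. If that model had kind (i) or (ii), some line would contain at least $n/3$ points of $P$. For small $c$ this contradicts the displayed inequality.
\end{proof}

\appendix

\section{Some combinatorial tools}\label{tools}

We quote three known results, and then prove two elementary lemmas.

\begin{theorem}[Cutting lemma \cite{cf}]\label{cutting}
Given $n$ lines in $\R^2$ and $1\leq r\leq n$, the plane can be divided into $O(r^2)$ convex polygons, possibly unbounded and each with at most three sides, so that the interior of each polygon meets at most $n/r$ of the lines.
\end{theorem}

\begin{theorem}[Szemer\'edi--Trotter \cite{st}]\label{st}
For $k\geq2$, the number of lines containing at least $k$ of $n$ given points is $O(n^2/k^3+n/k)$.
\end{theorem}

\begin{proposition}[{\cite[Proposition A.5]{gt}}]\label{almost}
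Let $\beta>0$ be below a suitable absolute constant. Let $A,B,C$ be subsets of an abelian group, each of size within $\beta m$ of $m$, such that $a+b\in C$ for all but at most $\beta m^2$ pairs $(a,b)\in A\times B$. Then there are a finite subgroup $H$ and elements $x,y$ such that $A$, $B$, $C$ differ in $O(\beta m)$ elements from $x+H$, $y+H$, $x+y+H$ respectively.
\end{proposition}

\begin{lemma}[Almost disjoint sets]\label{packing}
Let $S$ exceed a suitable absolute constant, and let $|Z|\leq S$. Suppose that $B_1,\dots,B_k\subset Z$ each have at least $S^{3/5}$ elements, and that $|B_i\cap B_j|\leq9$ for $i\neq j$. Then $k\leq2S^{2/5}$ and $\sum_i|B_i|\leq2S$.
\end{lemma}

\begin{proof}
For $l\leq k$, inclusion-exclusion gives $\sum_{i\leq l}|B_i|\leq S+9l^2/2$. This would be false for $l=\lfloor2S^{2/5}\rfloor+1$, so $k\leq2S^{2/5}$. Now take $l=k$.
\end{proof}

\begin{lemma}[Exposed points on a line]\label{line-lemma}
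Let $W\subset V\subset\R$ be finite, with $|V|\geq2$, and let $M\geq1$. For $x\in V$, let $g(x)$ be the distance from $x$ to $V\setminus\{x\}$. Call $x$ \emph{exposed} if, for some $N_x\geq8$, the interval
\[ I_x=[x-MN_xg(x),\,x+MN_xg(x)] \]
contains $N_x$ points of $W$ that are pairwise at least $g(x)/M$ apart. Then there are $O_M(|W|)$ exposed points.
\end{lemma}

\begin{proof}
Fix positive integers $a,b$, depending only on $M$, with $2^a\geq M$ and $2^b\geq16M2^a$. For $k\in\Z$, let $D_k$ be the set of half-open dyadic intervals of length $2^k$ that meet $W$. Let $E_k$ consist of those members of $D_k$ that share their ancestor in $D_{k+b}$ with another member of $D_k$. Then $|E_k|\leq2(|D_k|-|D_{k+b}|)$. As $|D_k|$ is non-increasing in $k$ and at most $|W|$, the sum telescopes to give
\begin{equation}\label{telescope}
\sum_{k\in\Z}|E_k|\leq2b|W|.
\end{equation}

Fix $k$, and consider the exposed points $x$ with $2^{k+a}\leq g(x)<2^{k+a+1}$. The $N_x$ points of $W$ attached to $x$ lie in distinct members of $D_k$. The interval $I_x$ meets at most $4MN_x2^{a-b}+2\leq N_x/2$ dyadic intervals of length $2^{k+b}$. Hence it meets at least $N_x/2$ members of $E_k$.

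By the Vitali covering lemma, we can choose disjoint intervals $I_x$ whose threefold enlargements contain all the points under consideration. Those points are at least $2^{k+a}$ apart, so the enlargement of $I_x$ contains $O(MN_x)$ of them. A member of $E_k$ is shorter than every $I_x$, so it meets at most two of the chosen intervals. Therefore $\sum N_x\leq4|E_k|$, the sum being over the chosen intervals, and there are $O(M|E_k|)$ points under consideration. Summing over $k$ and using \eqref{telescope} proves the lemma.
\end{proof}

\end{document}
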